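\documentclass[10pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\newcommand{\M}{\mathbb{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LK}{\mathcal{L}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Proj}{\mathtt{Proj}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\flag}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}

\title{A Second-Order Gaussian Kinematic Formula and Central Limit Theorems for the Geometry and Topology of Random Eigenfunctions on Compact Manifolds}
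\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Cammarota and Marinucci conjectured that, on a compact manifold with growing spectral multiplicities, the second Wiener chaos governs the Lipschitz-Killing curvatures of the excursion sets of random eigenfunctions. They also asked for a second-order Gaussian Kinematic Formula in arbitrary dimension. We give this formula, with no remainder, on every isotropy irreducible space. Away from the finitely many levels where its leading term vanishes, we prove the conjecture for spheres, standard tori and irreducible symmetric spaces of every dimension $d$. We also prove it for all asymptotically isotropic eigenspaces of frequency $\lambda$ and multiplicity much larger than $\lambda^{(d-1)/2}$. On Berger spheres, where the multiplicity has exactly this order, the conjecture is false. The reduction to the second chaos holds as well for narrow spectral windows on every compact manifold, and it extends to all Betti numbers at almost every level. To leading order, all these functionals fluctuate as deterministic multiples of one Gaussian variable.
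\end{abstract}

\begin{itemize}
\item \textbf{AMS Classification}: 60G60, 60F05, 58J50, 53C65, 60D05.
\item \textbf{Keywords and Phrases}: Gaussian Kinematic Formula, Lipschitz-Killing Curvatures, Betti Numbers, Random Eigenfunctions, Wiener Chaos, Berry's Cancellation
\end{itemize}

\section{Introduction}

Let $(\M,g)$ be a compact connected smooth Riemannian manifold without boundary, of dimension $d\geq 2$ and volume $|\M|$. The shape of an excursion set
\[
A_u(f)=\{x\in\M: f(x)\geq u\}
\]
is commonly summarized by two lists of numbers. The \emph{Lipschitz-Killing curvatures} $\LK_0,\dots,\LK_d$ are integrals of local quantities: $\LK_0$ is the Euler-Poincar\'e Characteristic, $\LK_{d-1}$ is half the area of the boundary, and $\LK_d$ is the volume. The \emph{Betti numbers} $\beta_0,\dots,\beta_{d-1}$, taken over a fixed field, count components and holes, and are not local.

Suppose that $f$ is a smooth centred Gaussian field of unit variance, whose induced metric $g^f=\E[df\otimes df]$ equals $\mu g$ for a constant $\mu>0$. The Gaussian Kinematic Formula (\cite{AT}, Chapter 13) then states that
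\begin{equation}\label{GKF}
\E[\LK_k(A_u(f))]=\sum_{j=0}^{d-k}\flag{k+j}{j}\Big(\frac{\mu}{2\pi}\Big)^{j/2}\LK_{k+j}(\M)\,H_{j-1}(u)\phi(u).
\end{equation}
Here $\phi$ is the standard Gaussian density, $H_j$ are the Hermite polynomials, and $H_{-1}(u)\phi(u)=\int_u^\infty\phi$. The flag coefficients are $\flag{k+j}{j}=\binom{k+j}{j}\omega_{k+j}/(\omega_k\omega_j)$, with $\omega_j$ the volume of the unit ball of $\R^j$.

We study the fluctuations around this mean for random eigenfunctions. Let $V_\lambda$ be the real span of the eigenfunctions of $-\Delta$ with eigenvalue in $[(\lambda-\eta)^2,\lambda^2]$, where $\lambda\to\infty$ along a sequence and $0\leq\eta=o(\lambda)$. The case $\eta=0$ is that of a single eigenspace. Put $n=\dim V_\lambda\geq1$, choose an orthonormal basis $e_1,\dots,e_n$ of eigenfunctions, and set
\[
f_\lambda=\sqrt{\frac{|\M|}{n}}\sum_{i=1}^n a_ie_i,\qquad K(x,y)=\E[f_\lambda(x)f_\lambda(y)],
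\]
where the $a_i$ are independent standard Gaussian variables. The variable that will account for all fluctuations is
\[
Z_\lambda=\frac1{\sqrt{2n}}\sum_{i=1}^n(a_i^2-1)=\sqrt{\frac n2}\,\frac1{|\M|}\int_\M H_2(f_\lambda(x))\,dx .
\]

Cammarota and Marinucci \cite{CM} proved that on $\mathbb S^2$ the centred Euler-Poincar\'e Characteristic is asymptotically a multiple of $Z_\lambda$. They conjectured (\cite{CM}, Section 1.3) that the second Wiener chaos dominates every Lipschitz-Killing curvature at non-zero levels, on compact manifolds with increasing multiplicities. They also posed the problem of finding the corresponding second-order version of (\ref{GKF}), in particular for $\mathbb S^d$ and $\mathbb T^d=\R^d/\mathbb Z^d$. In this paper we answer both questions, and show that the same mechanism governs the Betti numbers.

\subsection{Main Results}

A homogeneous manifold is \emph{isotropy irreducible} if the isometries fixing a point act irreducibly on the tangent space. Examples are $\mathbb S^d$, $\mathbb T^d$ and all irreducible compact symmetric spaces, such as projective spaces and compact simple Lie groups. For an eigenspace of such a manifold, invariance gives $K(x,x)=1$ and $g^{f_\lambda}=(\lambda^2/d)g$. We write $\Proj[X|q]$ for the projection of $X$ on the $q$-th Wiener chaos.

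\begin{theorem}\label{exact}
Let $\M$ be isotropy irreducible, $\eta=0$ and $\lambda>0$. For all $0\leq k\leq d$ and $u\in\R$, we have $\Proj[\LK_k(A_u(f_\lambda))|1]=0$ and
\[
\Proj[\LK_k(A_u(f_\lambda))|2]=\frac12\sum_{j=0}^{d-k}\flag{k+j}{j}\Big(\frac{\lambda^2}{2\pi d}\Big)^{j/2}\frac{\LK_{k+j}(\M)}{|\M|}\,H_1(u)H_j(u)\phi(u)\int_\M H_2(f_\lambda(x))\,dx .
\]
\end{theorem}

On a general manifold, symmetry is replaced by one of two asymptotic conditions.

\begin{condition}\label{iso}
Uniformly in $x$, $K(x,x)\to1$ and $d\lambda^{-2}g_x^{f_\lambda}\to g_x$.
\end{condition}

\begin{condition}\label{berry}
For every $S>0$, $K(x,y)-J(\lambda\,\dist(x,y))\to0$ uniformly on $\{\lambda\,\dist(x,y)\leq S\}$, where $J(r)$ is the average of $e^{ir\xi_1}$ over $\xi\in\mathbb S^{d-1}$.
\end{condition}

Condition \ref{berry} says that $f_\lambda$ converges locally to Berry's random wave; it implies Condition \ref{iso}. It holds on \emph{every} $\M$ when $\eta\to\infty$, by the local Weyl law (\cite{Hor}; see \cite{SW}, Section 2). For $\eta=0$ it holds on spheres, and on tori whenever the frequencies equidistribute.

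Whether the second chaos dominates is decided by the single number
\[
\theta_\lambda=\frac{n}{|\M|^2}\int_\M\int_\M|K(x,y)|^3\,dx\,dy .
\]
The average of $K^2$ is $1/n$, so $\theta_\lambda\geq n^{-1/2}$. Hence $\theta_\lambda\to0$ forces $n\to\infty$, and then $Z_\lambda$ converges in law to $Z\sim N(0,1)$.

\begin{theorem}\label{clt}
Assume Condition \ref{iso} and $\theta_\lambda\to0$. For all $0\leq k\leq d$ and $u\in\R$,
\begin{equation}\label{red}
\frac{\sqrt{2n}}{|\M|\lambda^{d-k}}\big\{\LK_k(A_u(f_\lambda))-\E[\LK_k(A_u(f_\lambda))]\big\}-c_k(u)Z_\lambda\longrightarrow0\quad\text{in }L^2(\Omega),
\end{equation}
where
\[
c_k(u)=\flag dk(2\pi d)^{-(d-k)/2}H_1(u)H_{d-k}(u)\phi(u).
\]
If $c_k(u)\neq0$, then $\LK_k=\LK_k(A_u(f_\lambda))$ is asymptotically Gaussian, with $\Var[\LK_k]\sim c_k(u)^2|\M|^2\lambda^{2(d-k)}/(2n)$. If moreover $\M$ is isotropy irreducible and $\eta=0$, then for large $\lambda$
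\[
\frac{\Var[\LK_k-\Proj[\LK_k|2]]}{\Var[\LK_k]}\leq C\theta_\lambda,\qquad
d_W\Big(\frac{\LK_k-\E[\LK_k]}{\sqrt{\Var[\LK_k]}},Z\Big)\leq C\sqrt{\theta_\lambda},
\]
where $d_W$ is the Wasserstein distance and $C=C(\M,u)$.
\end{theorem}

\begin{theorem}\label{theta}
Suppose that $K(x,x)$ is uniformly bounded. Then $\theta_\lambda\to0$ in each of the following cases:

a) Condition \ref{berry} holds;

b) $\M$ is an irreducible compact symmetric space and $\eta=0$;

c) $\M$ is a flat torus, $\eta=0$ and $n\to\infty$; here $\theta_\lambda\leq Cn^{-c}$ for some $c=c(d)>0$;

d) $\M$ is arbitrary, $\eta=0$ and $n/\lambda^{(d-1)/2}\to\infty$.
\end{theorem}

The conjecture thus holds on spheres, irreducible symmetric spaces and $\mathbb T^d$, with no arithmetic hypothesis beyond $n\to\infty$. In full generality it is false, and the exponent in d) is sharp in odd dimensions.

\begin{theorem}\label{sharp}
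Let $K(x,x)\equiv1$ and $u\neq0$. Then
\[
\frac{\Var[\Proj[\LK_d(A_u(f_\lambda))|2]]}{\Var[\LK_d(A_u(f_\lambda))]}\to1\quad\text{if and only if}\quad\theta_\lambda\to0 .
\]
For every odd $d\geq3$ there are a homogeneous metric on $\mathbb S^d$ and a sequence of its eigenspaces with $n\asymp\lambda^{(d-1)/2}$ and $\liminf\theta_\lambda>0$.
\end{theorem}

Our last result passes from the Euler-Poincar\'e Characteristic to each term of the alternating sum that defines it.

\begin{theorem}\label{betti}
Let $0\leq j\leq d-1$.

a) Under Condition \ref{iso}, $\Var[\beta_j(A_u(f_\lambda))]=O(\lambda^{2d}/n)$ for every $u\in\R$.

b) There is an absolutely continuous function $b_j$, not depending on $\M$, such that under Condition \ref{berry} we have $\E[\beta_j(A_u(f_\lambda))]/(|\M|\lambda^d)\to b_j(u)$ for every $u$, and, for almost every $u$,
\[
\frac{\sqrt{2n}}{|\M|\lambda^{d}}\big\{\beta_j(A_u(f_\lambda))-\E[\beta_j(A_u(f_\lambda))]\big\}+u\,b_j'(u)Z_\lambda\longrightarrow0\quad\text{in }L^2(\Omega).
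\]
\end{theorem}

The set of levels where $ub_j'(u)\neq0$ has positive measure (Remark \ref{nonzero}). At almost all of them we obtain the exact asymptotic variance and a Central Limit Theorem. The convergence is joint with (\ref{red}), so curvatures and Betti numbers at different levels are asymptotically perfectly correlated or anticorrelated, whenever their coefficients do not vanish.

\subsection{Discussion}

\subsubsection{Earlier Results on Lipschitz-Killing Curvatures}

On $\mathbb S^2$, the reduction (\ref{red}) was proved in \cite{MW} for the area, in \cite{Rossi} for the boundary length and in \cite{CM} for the Euler-Poincar\'e Characteristic. The volume on $\mathbb S^d$ was treated in \cite{MR}, and the three curvatures on $\mathbb T^2$ in \cite{CMR}. The simplification of the second chaos by Green's formula, which we use in a general form, is discussed in \cite{Vid}. For local functionals of Berry's Euclidean model see \cite{MN,GPS,Gro}; for the variance of nodal volumes of random waves on manifolds see \cite{ST}.

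For the Euler-Poincar\'e Characteristic on $\mathbb S^2$, Theorem \ref{exact} identifies the remainder left in \cite{CM}:
\[
\Proj[\LK_0|2]=\frac12\{\ell(\ell+1)H_2(u)+2\}\,u\phi(u)\,\frac1{2\ell+1}\sum_{i=1}^{2\ell+1}(a_i^2-1),\qquad \lambda^2=\ell(\ell+1).
\]
On $\mathbb S^d$, the classical bound $|K|\leq C(1+\lambda\sin\dist)^{-(d-1)/2}$ gives $\theta_\lambda=O(\lambda^{-1})$ for $d\geq4$, $O(\lambda^{-1}\log\lambda)$ for $d=3$, and $O(\lambda^{-1/2})$ for $d=2$. In the last case our Wasserstein bound is weaker than that of \cite{CM}, because we discard the oscillations of $K^3$.

\subsubsection{Earlier Results on Betti Numbers}

Laws of large numbers for components and Betti numbers are due to Nazarov and Sodin \cite{NS} and Wigman \cite{Wig}. Central Limit Theorems for smooth fields with short-range correlations appear in \cite{BMM1,HL,McA}, and a chaos expansion for the cluster count of the lattice free field in \cite{MM}. For Berry's model in a box of side $R$, Beliaev, McAuley and Muirhead bounded the variance of the component count by $CR^{(3d+1)/2}$ \cite{BMM2}, and from below by $cR^3$ at suitable levels when $d=2$ \cite{BMM3}. In \cite{BMM2} they point to $R^{d+1}$ as the expected order and raise the question of a Central Limit Theorem. On $\mathbb S^d$, where $n\asymp\lambda^{d-1}$, Theorem \ref{betti} gives the corresponding order $\lambda^{d+1}$ and the Central Limit Theorem for every Betti number. The use of pivotal critical points along a Gaussian interpolation comes from \cite{BMM2}.

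\subsection{Some comments and open questions}

The coefficients of $Z_\lambda$ all have one origin. Multiplying $f_\lambda$ by $\sigma$ moves the level from $u$ to $u/\sigma$, so a functional with mean $m(u)$ responds to a change of norm with slope $-um'(u)$. Our theorems say that nothing else contributes to leading order. This explains Berry's cancellation at $u=0$. It also shows that the variance of $\LK_k$ drops at the zeros of $H_{d-k}$, which must be set aside in the conjecture.

We do not determine the limit laws at these exceptional levels. We also do not know whether Theorem \ref{betti} b) holds at every level.

\subsection{Plan of the paper}

Section \ref{back} collects the tools. Section \ref{second} computes the first two chaoses, and Section \ref{var} bounds the others. Theorems \ref{theta} and \ref{sharp} are proved in Section \ref{third}, and Theorem \ref{betti} in Section \ref{top}. The Appendix contains two moment bounds.

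\section{Background and Notation}\label{back}

\subsection{The wavelength scale}

From now on we write $f=f_\lambda$, $V=V_\lambda$, $\theta=\theta_\lambda$, and, unless otherwise stated, \emph{we give $\M$ the metric $\lambda^2g$}. This multiplies $\LK_k$ by $\lambda^k$. The volume becomes $v=\lambda^d|\M|$, and the curvature tends to zero with all its derivatives. We renormalize the $e_i$, so that $f=\sqrt{v/n}\sum a_ie_i$. The norm of $L^2(\M)$ is $\|\cdot\|$, and $\Pi$ is the orthogonal projection on $V$, with kernel $(n/v)K$. Constants may depend on $u$, but not on $\lambda$. We have
\begin{equation}\label{L2}
\int K(x,y)^2dy=\frac vnK(x,x),\qquad\iint|K|^3=\frac{v^2\theta}{n},
\end{equation}
\begin{equation}\label{helm}
\|(\Delta+1)h\|\leq\frac{2\eta}\lambda\|h\|\quad(h\in V),\qquad\E|(\Delta+1)f(x)|^2\leq\Big(\frac{2\eta}\lambda\Big)^2K(x,x).
\end{equation}
Partition $\M$ into $O(v)$ Borel \emph{cells} $B$, of diameter at most a small constant $r_0$ and volume bounded below. Put
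\[
\rho_s(B,B')=\sup_{x\in B,\,y\in B'}\ \max_{a,b\leq s}|\nabla_x^a\nabla_y^bK(x,y)| .
\]

\begin{lemma}\label{PP}
For every $s\geq0$ and $h\in V$,
\[
\sum_B\sup_B|\nabla^sh|^2\leq C_s\|h\|^2,\qquad\sum_{B,B'}\rho_s(B,B')^3\leq C_s\frac{v^2\theta}n .
\]
If $K(x,x)$ is uniformly bounded, all moments of the $C^s$ norm of $f$ on a ball of fixed radius are uniformly bounded.
\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(\R)$ equal to one on $[0,1]$, so that $h=\chi(-\Delta)h$. By the semiclassical functional calculus (\cite{Zw}, Chapter 14), the kernel of $\chi(-\Delta)$ and its derivatives are $O((1+\dist)^{-d-1})$. H\"older's inequality then gives, for $x_B\in B$ and $p\geq1$,
\[
\sup_B|\nabla^sh|^p\leq C\int(1+\dist(x_B,y))^{-d-1}|h(y)|^p\,dy .
\]
Summing over $B$ with $p=2$ proves the first bound. The same argument in both variables, with $p=3$, proves the second. The last claim follows by taking $h=f$ and expectations.
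\end{proof}

In particular all derivatives of $K$ are bounded, so the convergences in Conditions \ref{iso} and \ref{berry} also hold for derivatives. Below, subscripts denote covariant derivatives in an orthonormal frame.

\begin{lemma}\label{cov}
Under Condition \ref{iso}, uniformly on $\M$,
\[
\E[ff_i]\to0,\quad\E[f_if_j]\to\frac{\delta_{ij}}d,\quad\E[ff_{ij}]\to-\frac{\delta_{ij}}d,\quad\E[f_kf_{ij}]\to0,\quad\E[f_{ik}f_{jl}-f_{il}f_{jk}]\to0 .
\]
\end{lemma}

\begin{proof}
The derivatives of $\E[f^2]$ and of $g^f$ tend to zero. The claims follow from the identities
\begin{gather*}
2\E[ff_i]=\nabla_i\E[f^2],\qquad\E[ff_{ij}]=\tfrac12\nabla_i\nabla_j\E[f^2]-g^f_{ij},\qquad
2\E[f_kf_{ij}]=\nabla_ig^f_{jk}+\nabla_jg^f_{ik}-\nabla_kg^f_{ij},\\
\E[f_{ik}f_{jl}-f_{il}f_{jk}]=\nabla_k\E[f_if_{jl}]-\nabla_l\E[f_if_{jk}]-\E[f_i(\nabla_k\nabla_l-\nabla_l\nabla_k)f_j],
\end{gather*}
since the last term is linear in the curvature.
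\end{proof}

Thus $(f(x),\nabla f(x))$ is uniformly non-degenerate for large $\lambda$. We need no non-degeneracy of the Hessian of $f$, or of $f$ at two points.

\subsection{Curvature measures and the Kac-Rice formula}

For a compact smooth domain $A\subset\M$, $\LK_k(A)$ is the total mass of a signed measure
\begin{equation}\label{LKC}
\LK_k(A;B)=\int_{A\cap B}\kappa_k\,dx+\int_{\partial A\cap B}\psi_k\,d\sigma
\end{equation}
(\cite{AT}, Section 10.7). Here $\kappa_k$ is a universal invariant polynomial in the curvature tensor. The function $\psi_k$ is a universal invariant linear combination of minors, of orders $0,\dots,d-1$, of the second fundamental form of $\partial A$. Its coefficients are polynomial in the curvature tensor and the normal.

For $A=A_u(f)$ the second fundamental form is, up to sign, the restriction of $\nabla^2f/|\nabla f|$ to $(\nabla f)^\perp$. Hence $|\nabla f|\psi_k=\Psi_x(\nabla f,\nabla^2f)$, where, by the Cauchy-Binet formula,
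\begin{equation}\label{Psi}
\Psi_x(p,Y)\text{ is a linear combination of minors of }Y\text{ with coefficients }O(|p|+|p|^{2-d}).
\end{equation}
This singularity is integrable in $p\in\R^d$.

Let $\Gamma$ be a smooth Gaussian field on a manifold $U$, with values in $\R^m$ or in a vector bundle, not necessarily centred, such that each $\Gamma(x)$ has a density $p_x$. Then $0$ is almost surely a regular value \cite{LS}; in particular there are no zeros if $m>\dim U$. If $m\leq\dim U$, the Kac-Rice formula states that
\begin{equation}\label{KR}
\E\int_{\Gamma^{-1}(0)}w\,d\sigma=\int_U\E[w\,\mathrm{Jac}\,\Gamma(x)\mid\Gamma(x)=0]\,p_x(0)\,dx
\end{equation}
for non-negative weights $w$ depending on $x$ and on the underlying Gaussian fields (\cite{AW}, Chapter 6; \cite{AAL}). Both sides are integrals of $w$ against measures, so the formula extends from continuous to Borel weights. The next two statements are proved in the Appendix.

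\begin{lemma}\label{zeros}
Let $\Gamma:[-2,2]^m\to\R^m$ be a smooth Gaussian field. Suppose that the densities $p_x$ are bounded by $C_0$, and that $\E\|\Gamma\|_{C^s}^q\leq C_{s,q}$ for all $s,q$. Then every moment of the number of zeros of $\Gamma$ in $[-1,1]^m$ is bounded in terms of these constants.
\end{lemma}

\begin{proposition}\label{moment}
Under Condition \ref{iso}, $\E[\LK_k(A_u(f);B)^2]\leq C$ for all cells and large $\lambda$. In the setting of Theorem \ref{exact}, $\LK_k(A_u(f))$ is square integrable for every $\lambda>0$.
\end{proposition}

\subsection{Wiener Chaos}

We use the following standard facts on $X=X(f)\in L^2(\Omega)$; each can be checked on Hermite polynomials in $a=(a_1,\dots,a_n)$, see \cite{NP}. Let $L(h)$ and $Q(h)$ be the first and second derivatives of $\tau\mapsto\E[X(f+\tau h)]$ at $0$, for $h\in V$. Then
\beg{equation}\label{proj}
\Proj[X|1]=L(f),\qquad\Proj[X|2]=\tfrac12\{Q(f)-\E[Q(f)]\},
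\end{equation}
\begin{equation}\label{radial}
\E[Q(f)]=\sqrt{2n}\,\E[XZ_\lambda]=\frac d{d\sigma}\Big|_{\sigma=1}\E[X(\sigma f)].
\end{equation}
Let $f'$ be an independent copy of $f$. For $0<t<1$ put $\eps=\sqrt{1-t^2}$ and $f^t=tf+\eps f'$. Mehler's formula reads
\begin{equation}\label{mehler}
\E[X(f)X'(f^t)]=\sum_{q\geq0}t^q\,\E[\Proj[X|q]\,\Proj[X'|q]].
\end{equation}
Define a random element $D_tX$ of $V$ by $\langle D_tX,h\rangle=\frac d{d\tau}|_{\tau=0}\E[X(f^t+\tau h)\mid f]$, for $h\in V$. Then
\begin{equation}\label{OU}
\Var[X]=\frac vn\int_0^12t\,\E\|D_tX\|^2dt,\qquad\E\langle D_tX,f\rangle=t\sqrt{2n}\,\E[XZ_\lambda].
\end{equation}

\subsection{Overview of the Proof}

We compute no Hermite coefficients. For a curvature, $Q$ is the quadratic form of a differential operator. By symmetry this operator acts on $V$ as a scalar, exactly or asymptotically, and (\ref{radial}) identifies the scalar from the first-order formula (\ref{GKF}). The higher chaoses are bounded by Cauchy's estimates in the variable $t$ of (\ref{mehler}). For Betti numbers we work with $D_tX$ instead. It is close to the projection on $V$ of a local function of $f$, and $\Pi$ removes the non-linear part of such a function when $\theta\to0$.

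\section{The Projection into the second Wiener Chaos}\label{second}

Fix $k$ and $u$, and put $X=\LK_k(A_u(f))$. For any $h\in C^\infty(\M)$, (\ref{LKC}) and (\ref{KR}) give
\begin{equation}\label{shift}
\E[\LK_k(A_u(f+h))]=\int_\M\G_x(h,\nabla h,\nabla^2h)\,dx .
\end{equation}
Writing $\gamma_x$ for the density of $(f(x),\nabla f(x))$, the integrand is
\begin{align*}
\G_x(z,p,Y)&=\kappa_k(x)\,\mathbb P(f(x)\geq u-z)\\
&\quad+\int_{\R^d}\gamma_x(u-z,q-p)\,\E\big[\Psi_x(q,Y+\nabla^2f(x))\mid f(x)=u-z,\ \nabla f(x)=q-p\big]dq .
\end{align*}
By (\ref{Psi}) we may differentiate under the integral, so $\G_x$ is smooth in $(z,p,Y)$. Let $\G_x'$ and $\G_x''$ be its first and second differentials at the origin, viewed as a linear and a quadratic form. Then
\begin{equation}\label{LQ}
L(h)=\int\G'_x(h,\nabla h,\nabla^2h)\,dx,\qquad Q(h)=\int\G''_x(h,\nabla h,\nabla^2h)\,dx,
\end{equation}
and these formulae extend $L$ and $Q$ to $C^\infty(\M)$.

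We note that $\G_x(0)$ is continuous in the metric and the covariance. Hence (\ref{GKF}) also holds for fields with degenerate Hessian, which are excluded in \cite{AT}: add a small independent non-degenerate field, normalize, and pass to the limit.

\begin{proposition}\label{structure}
a) $\G''_x(0,0,\xi\otimes\xi)=0$ for all $\xi$.

b) Under Condition \ref{iso}, $\G'_x$ and $\G''_x$ converge, uniformly in $x$ and the frame, to $O(d)$-invariant forms that depend only on $d,k,u$.
\end{proposition}

\begin{proof}
A minor of $Y+\nabla^2f$ is a sum of products of a minor of $Y$ and a minor of $\nabla^2f$. Thus $\G_x(0,0,Y)$ is a linear combination of minors of $Y$. Its quadratic part consists of $2\times2$ minors, which vanish on matrices of rank one. This proves a).

For b), identify a matrix $W$ with the double form $\sum W_{ik}\,dx^i\otimes dx^k$. Such forms commute, and the coefficients of $W^l$ are $l!$ times the minors of order $l$. For centred Gaussian $W$, Wick's formula gives $\E[W^{2l}]=(2l-1)!!\,(\E[W^2])^l$, and odd powers have mean zero. Therefore the expected minors of a Gaussian matrix are polynomials in its mean and its expected $2\times2$ minors.

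By Gaussian regression, $\G'_x$ and $\G''_x$ are thus universal continuous equivariant functions of the curvature tensor, of $\E[f^2]$ and of the tensors in Lemma \ref{cov}. All of these have universal $O(d)$-invariant limits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
The law of $f$ is invariant under isometries, and hence so are $L$ and $Q$. An invariant distribution on a homogeneous manifold is a multiple of the volume. Since $\int h=0$ for $h\in V$, the form $L$ vanishes on $V$.

Integrating by parts in (\ref{LQ}), we write $Q(h)=\langle h,Ph\rangle$, where $P$ is a real, formally self-adjoint, invariant differential operator of order at most four. Its symbol of order four vanishes by Proposition \ref{structure} a). A real self-adjoint operator cannot have odd order, so $P$ has order at most two. Its symbol of order two is an invariant quadratic form, hence a constant multiple of $|\xi|^2$ by irreducibility. After subtracting a multiple of $\Delta$, we are left with an invariant operator of order zero, that is, a constant.

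Consequently $Q(h)=\alpha\|h\|^2$ on $V$ for some $\alpha\in\R$, and (\ref{proj}) gives $\Proj[X|2]=\frac\alpha2\int H_2(f)$. Let $m(u)=\E[\LK_k(A_u(f))]$. Since $A_u(\sigma f)=A_{u/\sigma}(f)$, formula (\ref{radial}) gives $\alpha v=-um'(u)$. Thus
\[
\Proj[X|2]=-\frac{um'(u)}2\,\frac1v\int H_2(f).
\]
This identity keeps its form when we return to the original metric. It remains to differentiate (\ref{GKF}) with $\mu=\lambda^2/d$, using $(H_{j-1}\phi)'=-H_j\phi$.
\end{proof}

\begin{proposition}\label{asym}
Under Condition \ref{iso}, in $L^2(\Omega)$,
\[
\Proj[X|1]=o(v/\sqrt n),\qquad\Proj[X|2]=\frac v{\sqrt{2n}}\,c_k(u)Z_\lambda+o(v/\sqrt n).
\]
\end{proposition}

\begin{proof}
The invariant linear forms in $(z,p,Y)$ are spanned by $z$ and $\tr Y$, and $\int h=\int\Delta h=0$ for $h\in V$. By Proposition \ref{structure} b), $|L(h)|\leq o(1)\sqrt v\,\|h\|$ on $V$. Hence $\Var[L(f)]=o(v^2/n)$.

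The invariant quadratic forms are spanned by $z^2$, $|p|^2$, $-z\,\tr Y$, $(\tr Y)^2$ and $|Y|^2$. Recall Bochner's identity
\[
\int|\nabla^2h|^2=\int(\Delta h)^2-\int\mathrm{Ric}(\nabla h,\nabla h).
\]
Together with Green's formula and (\ref{helm}), it shows that each of the five forms integrates to $(1+o(1))\|h\|^2$, uniformly on $V$. So $Q(h)=(\alpha+o(1))\|h\|^2$, where $\alpha$ depends only on $d,k,u$. We may read off $\alpha$ from Theorem \ref{exact} on $\mathbb T^d$, which gives $\alpha=c_k(u)$. The error is a quadratic form in $a$ with $n$ eigenvalues of size $o(v/n)$, so its variance is $o(v^2/n)$.
\end{proof}

\section{Variance and Quantitative Central Limit Theorem}\label{var}

We separate strongly and weakly correlated pairs of cells, a device that goes back to \cite{ORW} and was combined with chaos expansions in \cite{DNPR}.

\begin{proposition}\label{higher}
Under Condition \ref{iso}, $\sum_{q\geq3}\Var[\Proj[X|q]]\leq Cv^2\theta/n$ for large $\lambda$.
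\end{proposition}

\begin{proof}
Fix cells $B,B'$. Write $X_B=\LK_k(A_u(f);B)$, $\rho=\rho_2(B,B')$ and
\[
r_q=\E[\Proj[X_B|q]\,\Proj[X_{B'}|q]].
\]
By Lemma \ref{PP}, it suffices to show that $|\sum_{q\geq3}r_q|\leq C\rho^3$. Let $\rho_*\in(0,1)$ be a small constant. If $\rho\geq\rho_*$, the bound follows from Proposition \ref{moment} and the Cauchy-Schwarz inequality.

Suppose that $\rho<\rho_*$. For $x\in B$ and $y\in B'$, the cross-covariances between $(f,\nabla f,\nabla^2f)(x)$ and $(f^t,\nabla f^t,\nabla^2f^t)(y)$ are $t$ times numbers of size at most $\rho$. In particular the vector
\[
w=(f(x),\nabla f(x),f^t(y),\nabla f^t(y))
\]
has an invertible covariance matrix $\Sigma(t)$, affine in $t$. Expand $X_B(f)X_{B'}(f^t)$ into four terms using (\ref{LKC}), and apply (\ref{KR}) on $B\times B'$. The expectation of each term is the integral over $B\times B'$ of a bounded number of expressions
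\begin{equation}\label{twopoint}
\int\det\Sigma(t)^{-1/2}\exp\{-\tfrac12w^T\Sigma(t)^{-1}w\}\,T_t(w)\,d\nu(w).
\end{equation}
Here $T_t(w)$ is the conditional expectation of a product of two minors of the Hessians. It is a polynomial in $w$, $t$ and the entries of $\Sigma(t)^{-1}$, with the explicit dependence on $t$ entering only through the cross-covariances. The signed measure $\nu$ does not depend on $t$. It is a product of two measures, each dominated by $C\,dz\,dp$ or by $C\delta_u(dz)(|p|+|p|^{2-d})dp$.

If $\rho_*$ is small enough, then for all complex $t$ with $|t|\rho\leq2\rho_*$ the matrix $\Sigma(t)^{-1}$ is bounded and has uniformly positive definite real part. So (\ref{twopoint}) is holomorphic and bounded by a constant in this disc. By (\ref{mehler}) and Cauchy's estimates, $|r_q|\leq C(\rho/2\rho_*)^q$. Summing over $q\geq3$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{clt}]
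Propositions \ref{asym} and \ref{higher} give (\ref{red}) after returning to the original metric. The variance asymptotics and the Central Limit Theorem follow.

In the isotropy irreducible case the first chaos vanishes and $\Proj[X|2]=\sigma_\lambda Z_\lambda$, with $\sigma_\lambda\sim c_k(u)v/\sqrt{2n}$. If $c_k(u)\neq0$, Proposition \ref{higher} gives the bound on the ratio of variances. The standardized variable is therefore within $C\sqrt\theta$ of $\pm Z_\lambda$ in $L^2(\Omega)$, hence also in Wasserstein distance. Finally, the Berry-Esseen bound for independent sums gives $d_W(Z_\lambda,Z)\leq Cn^{-1/2}\leq C\theta$.
\end{proof}

\section{The Third Moment of the Covariance}\label{third}

The first lemma turns local decay of $K$ into a global bound. Large values of $K(x,\cdot)$ cannot cluster, while the Helmholtz equation forces each of them to be surrounded by a large amount of $L^2$ mass.

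\begin{lemma}\label{decay}
Suppose that $K(x,x)\leq C_0$. Suppose also that there is a function $\omega$, tending to zero at infinity, such that for every $S$ we have $|K(x,y)|\leq\omega(\dist(x,y))+o(1)$ uniformly on $\{\dist(x,y)\leq S\}$. Then $\theta\to0$.
\end{lemma}

\begin{proof}
Fix $\delta>0$ and $S\geq1$, and let $E_x=\{y:|K(x,y)|>\delta\}$. We claim that, for large $\lambda$ and all $x$,
\begin{align}
\int_{B(y,S)}K(x,z)^2dz&\geq c\,\delta^2S&&\text{for all }y\in E_x,\label{mass}\\
\mathrm{vol}(E_x\cap B(z,S))&\leq C_\delta&&\text{for all }z\in\M,\label{sparse}
\end{align}
where $c$ and $C_\delta$ do not depend on $S$.

By Lemma \ref{PP} and (\ref{helm}), any sequence of functions $K(x,\cdot)$, read in normal coordinates at points $y\in E_x$, has a subsequence converging locally smoothly. The limit $w$ solves $\Delta w+w=0$ on $\R^d$, and $|w(0)|\geq\delta$. Its mean on the sphere of radius $r$ is $w(0)J(r)$. By the Cauchy-Schwarz inequality and Bessel asymptotics,
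\[
\int_{|z|\leq S}w^2\geq\delta^2\int_{|z|\leq S}J(|z|)^2dz\geq2c\,\delta^2S .
\]
This proves (\ref{mass}).

Next choose $R$ such that $\omega\leq\delta^2/(4C_0)$ on $[R,\infty)$. Let $y_1,\dots,y_N\in E_x\cap B(z,S)$ be $R$-separated. With suitable signs, for large $\lambda$,
\[
N^2\delta^2\leq\Big(\E\Big[f(x)\sum_i\pm f(y_i)\Big]\Big)^2\leq C_0\Big(C_0N+\frac{N^2\delta^2}{2C_0}\Big).
\]
Hence $N\leq2C_0^2/\delta^2$. Taking a maximal such family proves (\ref{sparse}).

Integrate (\ref{mass}) over $E_x$, and use Fubini's theorem, (\ref{sparse}) and (\ref{L2}). This gives $\mathrm{vol}(E_x)\leq C_\delta'v/(nS)$. Therefore
\[
\frac nv\int|K(x,y)|^3dy\leq C_0\delta+\frac{C_0^3C_\delta'}S .
\]
Let $\lambda\to\infty$, then $S\to\infty$, and then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theta}]
a) Apply Lemma \ref{decay} with $\omega=|J|$.

b) Fix $x$, and consider a subsequential limit of $K$ in normal coordinates at $x$. The flows of Killing fields converge, after rescaling, to translations, so the limit is a stationary covariance. By (\ref{helm}) it is the Fourier transform of a probability measure on the unit sphere of $T_x\M$. This measure is invariant under the identity component $\mathsf H$ of the isotropy group, which acts irreducibly. Hence the hypothesis of Lemma \ref{decay} holds with
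\[
\omega(r)=\sup_{|\xi|=|\zeta|=1}\Big|\int_{\mathsf H}e^{ir\langle\mathsf h\xi,\zeta\rangle}d\mathsf h\Big|,
\]
provided that this function tends to zero.

By irreducibility, the analytic function $\mathsf h\mapsto\langle\mathsf h\xi,\zeta\rangle$ has mean zero and is not identically zero. Its critical set is therefore a compact null set. Remove a neighbourhood of this set of arbitrarily small measure by a smooth cutoff; on the rest, integration by parts gives $O(1/r)$. The same cutoff works for nearby $(\xi,\zeta)$, so $\omega(r)\to0$ by compactness.

c) The $n$ frequencies form a set $\Lambda$ on a sphere of $\R^d$. Let $\mathcal E$ be the number of solutions of $\xi_1+\xi_2=\xi_3+\xi_4$ in $\Lambda$. The average of $K^4$ is $\mathcal E/n^4$, so $\mathcal E\geq\theta^2n^3$ by the Cauchy-Schwarz inequality. The Balog-Szemer\'edi-Gowers theorem (\cite{TV}, Section 2.5) then gives $\Lambda_0\subset\Lambda$ with
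\[
|\Lambda_0|\geq c\,\theta^Cn,\qquad|\Lambda_0-\Lambda_0|\leq C\theta^{-C}n .
\]
Define $\Lambda_i=\Lambda_{i-1}\cap(\Lambda_{i-1}-w_i)$, where $w_i$ is a most frequent non-zero difference in $\Lambda_{i-1}$. Then
\[
|\Lambda_i|\geq\frac{|\Lambda_{i-1}|(|\Lambda_{i-1}|-1)}{C\theta^{-C}n}.
\]
So $\Lambda_{d+1}$ is non-empty, unless $n\leq C'\theta^{-C'}$ with $C'=C'(d)$. If $\xi\in\Lambda_{d+1}$, then $\xi+\sum_{i\in I}w_i\in\Lambda$ for every $I\subset\{1,\dots,d+1\}$. For $i\neq j$ this implies
\[
2\langle w_i,w_j\rangle=|\xi+w_i+w_j|^2-|\xi+w_i|^2-|\xi+w_j|^2+|\xi|^2=0 .
\]
There are no $d+1$ non-zero orthogonal vectors in $\R^d$, so $n\leq C'\theta^{-C'}$.

d) We use the original metric. Sogge's theorem \cite{Sog} states that $\|h\|_p\leq C\lambda^{1/p}\|h\|_2$ for eigenfunctions, where $p=2(d+1)/(d-1)$. For $h=K(x,\cdot)$ we have $\|h\|_2^2\leq C/n$, whence
\[
n\int|K(x,y)|^pdy\leq C\lambda\,n^{-2/(d-1)}\to0 .
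\]
Since $K$ is bounded, $|K|^3\leq\delta K^2+C_\delta|K|^p$ for every $\delta>0$. Thus $\theta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
The Hermite expansion of the indicator of $[u,\infty)$ gives
\[
\Var[\Proj[\LK_d|q]]=\frac{(H_{q-1}(u)\phi(u))^2}{q!}\iint K^q .
\]
The term $q=1$ vanishes, the term $q=2$ is a positive constant times $v^2/n$, and the others sum to at most $v^2\theta/n$. So $\theta\to0$ is sufficient. Conversely, H\"older's inequality and $|K|\leq1$ give
\[
\frac n{v^2}\iint K^4\geq\frac n{v^2}\iint K^6\geq\theta^4 .
\]
The only common zero of $H_3$ and $H_5$ is the origin, so $\theta\to0$ is also necessary.

Now let $d=2m+1$ and view $\mathbb S^d$ in $\mathbb C^{m+1}$. Shrink the Hopf circles by the factor $(1+\tau)^{-1/2}$, with $\tau>0$ irrational. This Berger metric is $U(m+1)$-invariant. On harmonic polynomials of bidegree $(p,q)$, its Laplacian has eigenvalue
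\[
-(p+q)(p+q+2m)-\tau(p-q)^2 .
\]
As $\tau$ is irrational, the eigenvalue determines $\{p,q\}$. The real parts of holomorphic homogeneous polynomials of degree $\ell$ therefore form a full eigenspace, with
\[
\lambda\asymp\ell,\qquad n=2\binom{\ell+m}m\asymp\lambda^{(d-1)/2},\qquad K(z,w)=\mathrm{Re}\,\langle z,w\rangle^\ell .
\]
The argument of $\langle z,w\rangle$ is uniform and independent of its modulus, and $|\langle z,w\rangle|^{2l}$ has average $1/\binom{l+m}m$. Hence
\[
\theta\geq\frac n{v^2}\iint K^4=\frac34\binom{\ell+m}m\Big/\binom{2\ell+m}m\longrightarrow\frac3{2^{m+2}}>0 .
\]
\end{proof}

\section{Betti Numbers}\label{top}

In this section $X=\beta_j(A_u(f))$. The field $f$ is almost surely a Morse function, and $X$ is at most its number of critical points. So $X\in L^2(\Omega)$ by Lemma \ref{zeros}.

\subsection{Births and deaths}

Let $w$ be a smooth function on a closed ball $D$, and let $x$ be an interior critical point with value $u$. We call $x$ \emph{simple} in $D$ if it is non-degenerate and no other critical point of $w|_D$ or $w|_{\partial D}$ has value $u$. In that case, for small $\delta$, the set $A_{u-\delta}(w)\cap D$ is obtained, up to homotopy, by attaching an $i$-cell to $A=A_{u+\delta}(w)\cap D$. Here $i$ is the number of positive eigenvalues of $\nabla^2w(x)$. Let $\gamma\in\mathrm H_{i-1}(A)$ be the class of the attaching sphere, with $\gamma=0$ if $i=0$. We say that $x$ is
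\begin{itemize}
\item a \emph{birth} in $D$, if it is simple and $\gamma=0$;
\item a \emph{death} in $D$, if it is simple and $\gamma$ has non-zero image in $\mathrm H_{i-1}(A,A\cap\partial D)$;
\item \emph{undecided} in $D$, in all other cases.
\end{itemize}
If $w$ is extended beyond $D$, the class of a birth remains zero, and by excision the class of a death remains non-zero. Thus a birth raises the global $\beta_i$ by one, and a death lowers the global $\beta_{i-1}$ by one. For the same reason, births and deaths keep their type in any larger ball in which they are simple. Simplicity is an open condition in the smooth topology, and the type of a simple point is locally constant, by isotopy.

Take $D$ to be the ball of radius $R$ around $x$. Put $s_R=1$ for a birth with $i=j$, $s_R=-1$ for a death with $i=j+1$, and $s_R=0$ otherwise. Let $s_R^*$ be the indicator that $x$ is undecided.

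Let $F$ be Berry's field on $\R^d$, with covariance $J(|x-y|)$. Its values and gradients at two distinct points are jointly non-degenerate. Indeed, $P(\xi)e^{i\langle\xi,x\rangle}+P'(\xi)e^{i\langle\xi,y\rangle}$ cannot vanish on the unit sphere for affine $P,P'$ unless $P=P'=0$. By the statement on regular values preceding (\ref{KR}), all critical points of $F$ in a fixed ball are almost surely simple. Likewise, conditionally on $F(0)=u$ and $\nabla F(0)=0$, the origin is almost surely simple whenever it is non-degenerate.

With $\gamma_0$ the density of $(F(0),\nabla F(0))$, define
\[
\pi_R(u)=\gamma_0(u,0)\,\E\big[s_R\,|\det\nabla^2F(0)|\mid F(0)=u,\ \nabla F(0)=0\big],
\]
and define $\pi_R^*(u)$ in the same way with $s_R^*$. Then $\pi_R^*$ is non-increasing in $R$, and $|\pi_{R'}-\pi_R|\leq\pi_R^*$ for $R'\geq R$.

\begin{lemma}\label{undecided}
For $R\geq1$, $\int_\R\pi_R^*(u)\,du\leq C/R$.
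\end{lemma}

\begin{proof}
Let $D$ be the ball of radius $R/2$ around the origin, and let $r(u)$ be the rank of the map
\[
\mathrm H_*(A_u(F)\cap\partial D)\to\mathrm H_*(A_u(F)\cap D).
\]
It is zero for large $u$. As $u$ decreases, it can grow only at critical values of $F|_{\partial D}$, by at most one for each critical point. At an interior critical point undecided in $D$, the class $\gamma$ is a non-zero element of the image and is killed, so $r$ drops. The number of such points is therefore at most the number of critical points of $F|_{\partial D}$, whose mean is $O(R^{d-1})$ by (\ref{KR}).

Almost surely, a critical point in $D$ with $s_R^*=1$ is undecided in $D$. The expected number of these points is $\mathrm{vol}(D)\int\pi_R^*$, and the claim follows.
\end{proof}

Consequently $\mathcal U=\{u:\pi_R^*(u)\to0\}$ has full measure, and $\pi=\lim_R\pi_R$ exists on $\mathcal U$. We define
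\[
b_j(u)=\int_u^\infty\pi(z)\,dz .
\]

\subsection{The smoothed gradient}

For a bounded Borel weight $s=s(x,w)$, put
\[
I_t[s](x)=p_{t,x}(u,0)\,\E\big[s(x,f^t)\,|\det\nabla^2f^t(x)|\ \big|\ f,\ f^t(x)=u,\ \nabla f^t(x)=0\big],
\]
where $p_{t,x}$ is the density of $(f^t(x),\nabla f^t(x))$ given $f$. For fixed $t$ and $|s|\leq1$, Gaussian regression gives
\begin{equation}\label{poly}
|I_t[s](x)|\leq C_t\big(1+|f(x)|+|\nabla f(x)|+|\nabla^2f(x)|\big)^d .
\end{equation}

\begin{lemma}\label{grad}
Under Condition \ref{iso}, for large $\lambda$,
\[
\|D_tX-\Pi I_t[s_R]\|\leq\|I_t[s_R^*]\|,\qquad\E\|D_tX\|^2\leq\frac{Cv}{\sqrt{1-t^2}},
\]
where $C$ does not depend on $t$.
\end{lemma}

\begin{proof}
Condition on $f$, fix $h\in V$, and consider
\[
\Gamma(x,\tau)=\big(f^t(x)+\tau h(x)-u,\ \nabla f^t(x)+\tau\nabla h(x)\big).
\]
At a zero, its Jacobian is $|h|\,|\det\nabla^2(f^t+\tau h)|$, and this is almost surely non-zero. By Morse theory, $\tau\mapsto X(f^t+\tau h)$ is a step function that jumps only at zeros of $\Gamma$. Each zero attaches a cell if $h(x)>0$ and removes one if $h(x)<0$; simultaneous zeros can be treated one at a time. The contribution of a zero has modulus at most one, and equals $s_R\,\mathrm{sign}\,h(x)$ unless the point is undecided.

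Apply (\ref{KR}) on $\M\times[0,\tau_0]$, divide by $\tau_0$, and let $\tau_0\to0$. The integrands are continuous in $\tau$, because the conditional laws are translates of one non-degenerate Gaussian law on the affine space $\{w\in V:w(x)=u,\nabla w(x)=0\}$. We obtain
\begin{equation}\label{piv}
\Big|\langle D_tX,h\rangle-\int h\,I_t[s_R]\Big|\leq\int|h|\,I_t[s_R^*],\qquad|\langle D_tX,h\rangle|\leq\int|h|\,I_t[1].
\end{equation}
The first inequality gives the first claim. The second, with Lemma \ref{PP}, gives $\|D_tX\|^2\leq C\sum_B(\int_BI_t[1])^2$. It remains to prove that
\begin{equation}\label{cell}
\E\Big(\int_BI_t[1]\Big)^2\leq\frac C\eps .
\end{equation}

Choose $x_0\in B$, and set $\xi=f(x_0)/\sqrt{K(x_0,x_0)}$ and $h_0=\E[\xi f]\in V$. For small $r_0$ we have $h_0\geq1/2$ on a coordinate cube of size comparable to $r_0$, whose middle half contains $B$. Write $f=\xi h_0+f_\perp$, with $f_\perp$ independent of $\xi$, and similarly $f'=\xi'h_0+f'_\perp$. Put
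\[
\varphi=(u-tf_\perp-\eps f'_\perp)/h_0 .
\]
For $h=h_0$, the zeros of $\Gamma$ are the pairs $(x,\tau)$ with $\nabla\varphi(x)=0$ and $\tau=\varphi(x)-t\xi-\eps\xi'$. Computing their intensity at $\tau=0$ by first integrating over $\xi'$, we find
\[
\int_Bh_0\,I_t[1]=\E\Big[\sum_{x\in B:\,\nabla\varphi(x)=0}\frac1\eps\,\phi\Big(\frac{\varphi(x)-t\xi}\eps\Big)\ \Big|\ f\Big].
\]
Let $N$ be the number of terms in the sum. The field $\nabla\varphi=\nabla((u-f^t)/h_0)$ has bounded one-point densities, so $\E[N^2]\leq C$ by Lemma \ref{zeros}. Since $\xi$ is independent of $\varphi$, the inequalities of Jensen and Cauchy-Schwarz bound the second moment of the last display by
\[
\E[N^2]\,\sup_{z\in\R}\E\Big[\frac1{\eps^2}\,\phi\Big(\frac{z-t\xi}\eps\Big)^2\Big]\leq C\min\Big(\frac1{\eps^2},\frac1{t\eps}\Big)\leq\frac{C'}\eps .
\]
This proves (\ref{cell}).
\end{proof}

\begin{proposition}\label{linear}
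Assume Condition \ref{berry}, and fix $t$, $R$ and $u$. As $\lambda\to\infty$:

a) $\E[I_t[s_R](x)]\to\pi_R(u)$ and $\E[I_t[s_R^*](x)]\to\pi_R^*(u)$, uniformly in $x$;

b) $\inf_{c\in\R}\E\|\Pi I_t[s_R]-cf\|^2=o(v)$.
\end{proposition}

\begin{proof}
Write $f_x=f\circ\exp_x$, after choosing a frame at $x$. Along any sequence of points and frames, $(f_x,f'_x)$ converges in law, in the smooth topology on the ball of radius $R$, to a pair $(F,F')$ of independent Berry fields. By Skorokhod's theorem, applied to each component, we may assume that the convergence is almost sure.

The conditioning in $I_t$ adds to $f^t$ a linear combination of deterministic regression functions, with coefficients $(u-f^t(x),-\nabla f^t(x))$. These functions converge smoothly. At the limiting conditioned field, the origin is almost surely simple or degenerate: this holds for almost every $F$, because averaging over $F$ against the positive weight $p_{t,0}(u,0)$ gives, up to normalization, the conditioned law of Berry's field. In both cases $s_R|\det\nabla^2|$ and $s_R^*|\det\nabla^2|$ are continuous at that field. Uniform integrability follows from Lemma \ref{PP} and (\ref{poly}).

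Hence $I_t[s_R](x)$ converges in $L^2$ to the analogous functional $\Xi(F)$ of Berry's field, which is $O(d)$-invariant and has mean $\pi_R(u)$. The same holds for $s_R^*$. This proves a).

Since $F$ is analytic, it is determined by its derivatives at the origin. Given $\delta>0$, there is therefore a polynomial $\mathcal P$ in finitely many of these derivatives with $\E|\Xi(F)-\mathcal P(F)|^2<\delta$. By averaging, we may take $\mathcal P$ to be $O(d)$-invariant. Then $P(x)=\mathcal P(f_x)$ does not depend on the frame, and for large $\lambda$
\begin{equation}\label{approx}
\E\|\Pi(I_t[s_R]-P)\|^2\leq\E\|I_t[s_R]-P\|^2\leq\delta v .
\end{equation}

Let $P_q(x)=\Proj[P(x)|q]$; only finitely many of these are non-zero. The function $P_0$ converges uniformly to a constant, and $\Pi$ annihilates constants. So $\|\Pi P_0\|^2=o(v)$.

Next, $P_1(x)$ is a linear combination of derivatives of $f_x$ at the origin, whose coefficients are the expected partial derivatives of $\mathcal P$. They converge uniformly to the coefficients of an $O(d)$-invariant differential operator, that is, a polynomial in the Laplacian. As $\Delta F=-F$, there is a constant $c$ with $\E\|P_1-cf\|^2=o(v)$.

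Finally, let $q\geq2$. Wick's formula gives $|\E[P_q(x)P_q(y)]|\leq C\rho_s(B,B')^2$ for $x\in B$, $y\in B'$ and some $s$. By Lemma \ref{PP} and Theorem \ref{theta} a),
\[
\E\|\Pi P_q\|^2=\frac nv\iint K(x,y)\,\E[P_q(x)P_q(y)]\,dx\,dy\leq\frac{Cn}v\sum_{B,B'}\rho_s(B,B')^3\leq Cv\theta=o(v).
\]
Together with (\ref{approx}), this proves b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{betti}]
Part a) follows from (\ref{OU}) and Lemma \ref{grad}.

For the mean in b), Morse theory shows that $X$ differs from the sum of $s_R$ over the critical points in $A_u(f)$ by at most the corresponding sum of $s_R^*$. Since $f^t$ has the law of $f$, the expectations in Proposition \ref{linear} a) are the Kac-Rice intensities of these sums at each level. They have uniform Gaussian tails in the level. Integrating over the level and using Lemma \ref{undecided},
\[
\limsup_{\lambda\to\infty}\Big|\frac{\E[X]}v-\int_u^\infty\pi_R\Big|\leq\frac CR .
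\]
Letting $R\to\infty$ gives $\E[X]/v\to b_j(u)$.

Now let $u\in\mathcal U$ be such that $b_j'(u)=-\pi(u)$; this holds for almost every $u$. Fix $t$. For $I\geq0$ we have $\E[I^2]\leq(\E[I]\,\E[I^3])^{1/2}$. So (\ref{poly}) and Proposition \ref{linear} a) give
\begin{equation}\label{small}
\limsup_{\lambda\to\infty}\frac1v\E\|I_t[s_R^*]\|^2\leq C_t\,\pi_R^*(u)^{1/2},
\end{equation}
which tends to zero as $R\to\infty$. By Lemma \ref{grad} and Proposition \ref{linear} b),
\begin{equation}\label{near}
\inf_{c\in\R}\E\|D_tX-cf\|^2=o(v).
\end{equation}

Put $Y=X-\E[X]-\E[XZ_\lambda]Z_\lambda$. The element $D_tZ_\lambda$ is a deterministic multiple of $f$, and $\E\langle D_tY,f\rangle=0$ by (\ref{OU}). Hence $\E\|D_tY\|^2$ equals the infimum in (\ref{near}). It is at most $Cv/\sqrt{1-t^2}$ by Lemma \ref{grad}. Dominated convergence in (\ref{OU}) now gives
\[
\Var[Y]=o(v^2/n).
\]

It remains to compute $\E[XZ_\lambda]$. Since $\E[f\mid f^t]=tf^t$, we have $\E[f(x)I_t[s_R](x)]=tu\,\E[I_t[s_R](x)]$. Combining this with (\ref{OU}), Lemma \ref{grad}, Proposition \ref{linear} a) and (\ref{small}),
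\[
\limsup_{\lambda\to\infty}\Big|\frac{\sqrt{2n}}v\,\E[XZ_\lambda]-u\,\pi_R(u)\Big|\leq C_t\,\pi_R^*(u)^{1/4}.
\]
Letting $R\to\infty$, we obtain $\sqrt{2n}\,\E[XZ_\lambda]/v\to-ub_j'(u)$, as required.
\end{proof}

\begin{remark}\label{nonzero}
By \cite{CS}, every closed connected hypersurface of $\R^d$ occurs, up to diffeomorphism, as a regular component of $F^{-1}(0)$ with positive probability. By local convergence, $\E[\beta_j(f^{-1}(0))]\geq cv$ for $0\leq j\leq d-1$. The Mayer-Vietoris sequence gives
\[
\beta_j(f^{-1}(0))\leq\beta_j(A_0(f))+\beta_j(A_0(-f))+\beta_{j+1}(\M),
\]
so $b_j(0)>0$. Since $b_j$ is absolutely continuous and tends to zero at $+\infty$, its derivative is non-zero on a set of positive measure.
\end{remark}

\section{Appendix: Proof of Lemma \ref{zeros} and Proposition \ref{moment}}

The idea of controlling a smooth map by a polynomial approximation is due to Yomdin \cite{Yom}. Moment bounds under non-degeneracy of higher jets are proved in \cite{GS,AL}.\medskip

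\begin{proof}[Proof of Lemma \ref{zeros}]
Let $N$ be the number of zeros. Fix $q\geq1$ and let $D$ be a large integer. We show that $\mathbb P(N>D^m)\leq CD^{-q}$, which suffices.

By (\ref{KR}), the expected number of zeros with Jacobian at most $D^{-q}$ is at most $CD^{-q}$. For any fixed $s$, Markov's inequality gives $\mathbb P(\|\Gamma\|_{C^s}>D)\leq CD^{-q}$. We may therefore assume that $\|\Gamma\|_{C^s}\leq D$ and that every zero $x_0\in[-1,1]^m$ satisfies
\[
\|\Gamma'(x_0)^{-1}\|\leq b:=CD^{m-1+q}.
\]
Let $r=c/(bD)$ with $c$ small. On the ball $B(x_0,2r)$ we have $\|\Gamma'(x_0)^{-1}\Gamma'-\mathrm{Id}\|\leq1/4$, so $\Gamma$ is injective there. The balls $B(x_0,r)$ are thus disjoint.

By Jackson's theorem with simultaneous approximation of derivatives \cite{BBL}, there is a polynomial map $P$ of degree at most $D$ with $\|\Gamma-P\|_{C^1}\leq CD^{2-s}$ on $[-3/2,3/2]^m$. Choose $s=s(m,q)$ so large that $bCD^{2-s}\leq r/4$ for large $D$. Then $x\mapsto x-\Gamma'(x_0)^{-1}P(x)$ is a contraction of ratio $1/2$ on $B(x_0,r)$, and it moves the centre by at most $r/4$. Its fixed point is a non-degenerate zero of $P$ in this ball. By B\'ezout's theorem, $N\leq D^m$.
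\end{proof}

\begin{proof}[Proof of Proposition \ref{moment}]
The first term in (\ref{LKC}) is bounded. For the second, we use normal coordinates on a small cube containing $B$. By symmetry among the coordinates, it is enough to treat the part of $\{f=u\}$ where $|\partial_df|\geq|\partial_if|$ for all $i$.

There the level set is locally a graph $x_d=\varphi(x')$, with $\partial_i\varphi=-\partial_if/\partial_df\in[-1,1]$. In these coordinates, its second fundamental form is a bounded multiple of the Hessian $\varphi''$ plus a bounded matrix. Therefore $|\psi_k|\,d\sigma$ is at most $C\,dx'$ times the sum of the absolute values of all minors of $\varphi''$, including the empty minor $1$.

Each such minor is, up to sign, the Jacobian of a map
\[
x'\mapsto\big((x_i)_{i\in I},(\partial_l\varphi)_{l\in I'}\big),\qquad I,I'\subset\{1,\dots,d-1\},\quad|I|+|I'|=d-1 .
\]
By the area formula, the integral of its absolute value is at most $\int N(y,z)\,dy\,dz$, taken over a bounded set. Here $N(y,z)$ counts the points of the cube, on the slice $\{x_I=y\}$, at which
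\[
f=u,\qquad\partial_lf+z_l\,\partial_df=0\quad(l\in I').
\]
This is a system of $|I'|+1$ equations in $|I'|+1$ variables. Its one-point densities are uniformly bounded, because $(f,\nabla f)$ is uniformly non-degenerate. Lemmas \ref{PP} and \ref{zeros} give $\E[N(y,z)^2]\leq C$, and Minkowski's inequality completes the proof of the first statement. The second follows in the same way, with the cubes and constants depending on $\lambda$.
\end{proof}

\end{document}
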